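\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\newcommand\bP{{\bf P}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\kbar{\bar{k}}
\newcommand\lhat{\widehat{\lambda}}
\newcommand\hhat{\widehat{h}}
\renewcommand\phi{\varphi}

\begin{document}

\title[Rational and transcendental canonical heights]{Rational and transcendental values of dynamical canonical heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a self-map of $\P^1$ of degree $d\geq 2$ over the function field of a curve in characteristic $0$. We prove that a local canonical height of $f$ takes only rational values if and only if $f$ has potential good reduction, is affine Bernoulli, or is strongly polynomial-like. This extends to every degree the classification obtained by DeMarco and Ghioca for $d=2$. For all other maps, the local heights contain a Cantor set of positive dimension. We also show that global canonical heights need not be rational: for all $N,d\geq 2$, an explicit endomorphism of $\P^N$ of degree $d$ over $\Q(t)$ has rational points whose canonical heights are Liouville numbers. In positive characteristic, irrational global heights occur already on $\P^1$.
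\end{abstract}

\maketitle

\section{Introduction}

Let $k=K(X)$ be the function field of a smooth projective curve over an algebraically closed field $K$, of characteristic $0$ unless stated otherwise. To a morphism $f:\P^N\to\P^N$ of degree $d\geq 2$ over $k$, Call and Silverman \cite{CS} attached the canonical height
$$\hhat_f(a)=\lim_{n\to\infty} d^{-n}\,h(f^n(a)),$$
which is a sum of local heights $\lhat_{f,v}$ over the places $v$ of $k$. The construction is modeled on the N\'eron--Tate height, whose local and global values over $k$ are rational numbers. DeMarco and Ghioca \cite{DG} found that, for maps of $\P^1$, the local heights can be irrational. They gave examples in each degree, determined which quadratic maps behave in this way, and asked whether the global height is nevertheless always rational. In this article we complete their local classification, and we show that global rationality fails in every dimension $N\geq 2$.

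\subsection{Local rationality}
We write $k_v$ for the completion of $k$ at $v$, and $\C_v$ for the completion of an algebraic closure of $k_v$. Our main result is the following.

\begin{theorem}\label{classification}
Let $v$ be a place of $k$. Every $f\in k(z)$ of degree $d\geq 2$ belongs to exactly one of four classes:
\begin{enumerate}
\item the maps with potential good reduction at $v$;
\item the maps that are affine Bernoulli at $v$;
\item the maps that are strongly polynomial-like at $v$;
\item the maps for which $\lhat_{f,v}(a)$ is irrational for some $a\in\C_v$.
\end{enumerate}
\end{theorem}

Following Favre and Rivera-Letelier \cite{FRL}, we call $f$ \emph{affine Bernoulli} if the Berkovich line over $\C_v$ contains a compact segment $I$, free of classical points, such that $f^{-1}(I)$ is a union of at least two subsegments of $I$, each mapped affinely onto $I$ with slope at least $2$ in absolute value. Latt\`es maps without potential good reduction are examples.

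We call $f$ \emph{strongly polynomial-like} if it does not have potential good reduction and, after conjugation by a M\"obius transformation over $\kbar$, it can be written as a quotient $P/Q$ of coprime polynomials so that
\begin{equation}\label{spl}
f^{-1}(D)\subset D \quad\text{and}\quad |Q|_v \text{ is constant on } f^{-1}(D),
\end{equation}
where $D=\{z\in\C_v:|z|_v\leq 1\}$. Every polynomial satisfies \eqref{spl} after a rescaling. Whether a given map is strongly polynomial-like is decided by a finite test; see Remark \ref{finite test}.

For $d=2$, the classification is \cite[Theorem 1.5]{DG}. There, class (3) is described by the condition $|\alpha|_v=|\beta|_v>1>|\gamma|_v$ on the fixed-point multipliers, and class (2) is absent, as affine Bernoulli maps have degree at least $4$. Comparing the two theorems shows that the two descriptions of class (3) agree. The proof in \cite{DG} runs through Kiwi's list of quadratic Julia sets \cite{Kiwi}; ours needs no such list.

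The examples of \cite[Theorems 1.2 and 1.3]{DG} realize arbitrary digit sequences as local heights. Every map in class (4) turns out to do so. Let $J$ denote the Berkovich Julia set of $f$ at $v$.

\begin{theorem}\label{many}
Suppose that $f$ lies in none of the classes \textup{(1)--(3)}.
\begin{enumerate}
\item[(a)] The points with transcendental local height form a dense $G_\delta$ subset of the nonempty set $J\cap\C_v$.
\item[(b)] There are a finite extension $L$ of $k_v$, an integer $n\geq1$, and rational numbers $\alpha$ and $\beta\neq0$ such that each of the numbers
$$\alpha+\beta\sum_{j\geq 0}\epsilon_j\,d^{-nj},\qquad \epsilon_j\in\{0,1\},$$
equals $\lhat_{f,v}(a)$ for some $a\in J\cap L$.
\end{enumerate}
\end{theorem}

In particular, the set of values of $\lhat_{f,v}$ either lies in $\Q$ or has positive Hausdorff dimension.

\subsection{Rigidity}
Both theorems rest on the following statement.

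\begin{theorem}\label{rigidity}
Suppose that some disk in $\C_v$ meets $J$, and that $\lhat_{f,v}$ is constant on the intersection. Then $f$ is strongly polynomial-like at $v$.
\end{theorem}

This is a non-archimedean relative of Lopes's theorem \cite{Lopes}, which characterizes complex polynomials by the equality of the canonical measure and the harmonic measure at $\infty$. The closest earlier work is that of Okuyama and Stawiska \cite{OS}. Assuming this equality on a non-archimedean Julia set, with $\infty$ in an invariant Fatou component and no potential good reduction, they proved that the component is totally invariant. They also gave examples showing that $f$ need not be a polynomial. The hypothesis of Theorem \ref{rigidity} is only local, and its conclusion describes the maps completely.

\subsection{Global irrationality}
The rationality of $\hhat_f$ for endomorphisms in higher dimension is raised in \cite[\S1.4]{DG}, in connection with orbit intersections. We show that it is false.

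\begin{theorem}\label{plane}
Fix $N\geq2$ and $d\geq 2$, and put $m=d-1$. Let $f$ be the endomorphism of $\P^N$ over $\Q(t)$ sending $(x:y:z:w_3:\cdots:w_N)$ to
$$\big(x(tx^m+y^m):y(ty^m+z^m):z(tz^m+x^m):tw_3^d:\cdots:tw_N^d\big),$$
and let $a_r=(1:t:t^r(1+t^3):0:\cdots:0)$. Then $\hhat_f(a_r)$ is a Liouville number for every integer $r\geq 4$. These numbers generate a field of infinite transcendence degree over $\Q$.
\end{theorem}

The heights here are taken over $K(t)$. The theorem gives examples over any $k$, since choosing a nonconstant $t\in k$ only multiplies heights by $[k:K(t)]$. For instance, when $N=d=2$ we find over $K(t)$ that
$$\hhat_f(a_4)=7+2^{-5}+2^{-11}+2^{-19}+2^{-34}+2^{-96}+\cdots.$$
The mechanism is borrowed from real dynamics. The map is modeled on the cyclic competition system of May and Leonard \cite{ML}, in which orbits spiral toward a triangle of saddles and linger longer at each visit.

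In positive characteristic, one dimension suffices.

\begin{theorem}\label{char p}
For each prime $p$ there is a map $f\in\F_p(t)(z)$ of degree $p^2$ for which $\hhat_f(t^2)$ is irrational.
\end{theorem}

\subsection{The remaining case}
We do not settle \cite[Question 1.6]{DG} itself, which concerns $\hhat_f$ on $\P^1(\kbar)$ in characteristic $0$. By Theorem \ref{classification}, the answer is affirmative for every map that avoids class (4) at all places, and for no other map can it be obtained by proving rationality on all of $\C_v$. DeMarco and Mavraki \cite{DM}, working with constant field a number field, proved that $\hhat_f(a)$ is rational when $a$ is in the Fatou set at every place. They conjectured that all non-preperiodic points have this property. Theorems \ref{plane} and \ref{char p} show that an affirmative answer must depend on both the dimension and the characteristic.

\section{Notation and background}

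\subsection{Heights}
Each valuation is normalized by $v(k^*)=\Z$, and $|\cdot|=|\cdot|_v=e^{-v(\cdot)}$. Thus $\log|\C_v^*|=\Q$. We put $D(a,r)=\{z\in\C_v:|z-a|\leq r\}$.

If $F$ is a homogeneous lift of $f$ and $\|\cdot\|$ is the maximum norm, set
$$G_{F,v}(Z)=\lim_{n\to\infty}d^{-n}\log\|F^n(Z)\|.$$
Then $\hhat_f(a)=\sum_vG_{F,v}(A)$ for any lift $A$ of a point $a\in\P^N(k)$. For $f=P/Q\in k(z)$, let $F$ be the homogenization of $(P,Q)$. The local canonical height is
$$\lambda(z)=\lhat_{f,v}(z)=G_{F,v}(z,1).$$
It is unchanged when $F$ is replaced by an iterate. Writing $F^n(z,1)=(P_n(z),Q_n(z))$, we have
\begin{equation}\label{functional}
\lambda(f^n(z))=d^n\lambda(z)-\log|Q_n(z)|\qquad\text{if } Q_n(z)\neq0.
\end{equation}
If $M(z)=(az+b)/(cz+e)$, then any local height for $M^{-1}\circ f\circ M$ has the form
\begin{equation}\label{coordinates}
\lambda(M(z))+\log|cz+e|+\rho,\qquad\rho\in\Q.
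\end{equation}
The rationality of $G_{F,v}$ on the lifts of a point is therefore unaffected by changing coordinates, by iterating $f$, or by moving the point along its orbit.

\subsection{The Berkovich line}\label{berkovich}
Let $\bP^1$ be the Berkovich projective line over $\C_v$, with Gauss point $\zeta_0$. A \emph{direction} from $x$ is a component of $\bP^1\setminus\{x\}$. We write $x<y$, and say that $x$ is \emph{below} $y$, if $y\neq x$ lies on the path from $x$ to $\infty$. For a polynomial $Q$, the function $|Q|$ is nondecreasing in this order. We put $J_I=J\cap\P^1(\C_v)$. The following facts are standard; see \cite[Chapters 7--10]{BR} and \cite{Benedetto:book}.

\begin{enumerate}
\item[(B1)] The map $f$ is open, and sends an open disk onto an open disk or onto $\bP^1$. It induces a surjection from the directions at $y$ to those at $f(y)$, and the image of a direction contains the corresponding direction at $f(y)$.
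\item[(B2)] The preimage of an open disk has finitely many components, each mapping onto it. The preimage of a closed disk $B$ with Type II boundary is a finite disjoint union of connected affinoids, each finite over $B$ and with boundary in $f^{-1}(\partial B)$.
\item[(B3)] The set $J$ is compact and totally invariant, and the backward orbit of each of its points is dense in it. If $J_I$ is nonempty, then it is infinite and dense in $J$. Fatou components map onto Fatou components.
\item[(B4)] The function $\lambda$ extends to a continuous subharmonic function on $\bP^1\setminus\{\infty\}$, whose Laplacian is the canonical measure $\mu_f$. The support of $\mu_f$ is $J$.
\end{enumerate}

By (B4), the slope of $\lambda$ along an increasing path is the $\mu_f$-measure of the disk lying below the current point. Hence $\lambda$ is constant on any open disk that avoids $J\cup\{\infty\}$, and
\begin{equation}\label{strict}
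x\in J,\quad x<y<\infty\quad\Longrightarrow\quad\lambda(x)<\lambda(y).
\end{equation}
We also record a consequence of (B1) and total invariance. If two directions from $f^n(y)$ meet $J$, then so do two directions from $y$, and at most one of these contains $\infty$. Thus
\begin{equation}\label{below}
\text{two directions from $f^n(y)$ meet $J$}\ \Longrightarrow\ \text{some point of $J$ is below $y$}.
\end{equation}

\subsection{Fatou components and repelling cycles}
We quote two structure theorems, valid for $f\in k(z)$ of degree at least $2$. Part (a) of the first is due to Rivera-Letelier \cite{RL}, and part (b) to Benedetto \cite[Theorem 5.1]{Benedetto:wandering}; see also \cite[\S3 and Appendix]{DF} and \cite[Chapter 9]{Benedetto:book}.

\begin{theorem}\label{components}
Let $U$ be a Fatou component of $f$.
\begin{enumerate}
\item[(a)] If $f(U)=U$, then either all orbits in $U$ converge to an attracting classical fixed point in $U$, or $\partial U$ is a finite set of periodic Type II points.
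\item[(b)] If $U$ is not preperiodic, then some forward image of $U$ is an open disk whose boundary is a periodic Type II point.
\end{enumerate}
\end{theorem}

The equivalence in the next theorem is part of \cite[Corollaire D]{FRL}; see also Luo \cite{Luo}. The density statement is due to B\'ezivin \cite{Bezivin}.

\begin{theorem}\label{repelling}
The following are equivalent: $J_I$ is empty; $f$ has no repelling classical periodic point; $f$ has potential good reduction or is affine Bernoulli. When these fail, the repelling classical periodic points are dense in $J_I$.
\end{theorem}

In the case of potential good reduction, $J$ is a single Type II point. In the affine Bernoulli case, it is an infinite subset of the segment $I$.

\section{The local height on the Fatou set}

In this section we show that irrational values can occur only on the Julia set. For algebraic points over a number field of constants, this is due to DeMarco and Mavraki \cite{DM}. We include a proof in the generality we need.

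\begin{prop}\label{fatou}
If $a\in\C_v$ lies in the Fatou set, then $\lambda(a)\in\Q$.
\end{prop}

\begin{proof}
We may change coordinates, iterate $f$, and move $a$ along its orbit. By Theorem \ref{components}, two cases remain.

In the first, the orbit of $a$ converges to an attracting fixed point $p\neq\infty$. As $\lambda$ is constant near $p$, we may assume that $\lambda(a)=\lambda(p)$. By \eqref{functional}, $(d-1)\lambda(p)=\log|Q(p)|\in\Q$.

In the second, $a$ lies in a Fatou component $U$ whose boundary is a finite set of periodic Type II points. Choose the coordinate so that $\infty\notin\overline U$. If $y\in\partial U$ has period $n$, then $(d^n-1)\lambda(y)=\log|Q_n(y)|$, so $\lambda(y)\in\Q$. Let $\Gamma$ be the finite tree spanned by $\partial U$; it is a point if $U$ is a disk. Its vertices are of Type II, so its edges have rational lengths.

The function $\lambda$ is harmonic on $U$. It is therefore constant on each component of $U\setminus\Gamma$ and affine on each edge of $\Gamma$, and its outgoing slopes sum to zero at each interior vertex. These conditions form a linear system over $\Q$ for the values at the interior vertices, and the maximum principle shows that its solution is unique. Hence $\lambda$ is rational at all vertices, and then at all Type II points of $\Gamma$. The path from $a$ first meets $\Gamma$ at such a point, where $\lambda$ takes the value $\lambda(a)$.
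\end{proof}

\section{Rigidity}

In this section we prove Theorem \ref{rigidity}, and we assume its hypothesis throughout. In particular $J_I$ is nonempty, so $f$ does not have potential good reduction. We first determine the shape of $J$. We then show that $\lambda$ is constant on all of $J$ in a suitable coordinate, and finally we deduce \eqref{spl}.

\subsection{The shape of the Julia set}

\begin{lemma}\label{ends}
For each $x\in J$, only one direction from $x$ meets $J$.
\end{lemma}

\begin{proof}
By hypothesis and the density of $J_I$ in $J$, there is an open Berkovich disk $\Delta\not\ni\infty$ meeting $J$ such that $\lambda$ is constant on $\Delta\cap J$. By (B3), we have $x=f^n(y)$ for some $y\in\Delta\cap J$ and some $n$. If two directions from $x$ met $J$, then \eqref{below} would give a point $w\in J$ below $y$. This point lies in $\Delta$, and $\lambda(w)<\lambda(y)$ by \eqref{strict}, a contradiction.
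\end{proof}

Let $B$ be the closed Berkovich unit disk.

\begin{lemma}\label{normal form}
After a conjugation over $\kbar$, the following hold:
\begin{enumerate}
\item[(i)] $\infty$ is an attracting fixed point, and $J\subset f^{-1}(B)\subset B$;
\item[(ii)] at least two directions from $\zeta_0$ meet $J$;
\item[(iii)] if $a\in J_I$, then every point of the arc $(a,\zeta_0]$ tends to $\infty$ under iteration.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the union of all open arcs joining two distinct points of $J$. By Lemma \ref{ends}, $T$ is disjoint from $J$. Moreover, any finite subset of $J$ is the set of endpoints of the tree it spans, so $T$ is connected. Therefore $T$ lies in a single Fatou component $U$. Since $J\subset\overline T$, we have $\partial U=J$.

The closure of the Fatou component $f(U)$ is connected and contains $f(J)=J$, so it contains $T$. As $T$ lies in the Fatou set, it follows that $T\subset f(U)$, and so $f(U)=U$. The boundary of $U$ contains a classical point. By Theorem \ref{components}(a), all orbits in $U$ converge to an attracting classical fixed point, which we move to $\infty$.

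Let $\zeta$ be the boundary point of the smallest closed disk in $\bP^1\setminus\{\infty\}$ containing $J$. We claim that $\zeta\notin J$. Otherwise $U$ would lie in the direction of $\infty$ from $\zeta$, forcing $J=\partial U=\{\zeta\}$. By compactness of $J$ and minimality of the disk, $J$ meets at least two directions below $\zeta$. Thus $\zeta$ is of Type II, and an affine change of coordinates over $\kbar$ takes it to $\zeta_0$. This gives (ii). It also gives (iii), because $(a,\zeta_0]\subset T\subset U$.

The open disk $W=\bP^1\setminus B$ avoids $J$, and hence so does $f(W)$. By (B1), $f(W)$ is an open disk containing $\infty$. Its complement is a closed disk containing $J$, and therefore containing $B$. Thus $f(W)\subset W$. This says that $f^{-1}(B)\subset B$, and $J=f^{-1}(J)\subset f^{-1}(B)$.
\end{proof}

\subsection{From local to global constancy}
From now on we work in the coordinate of Lemma \ref{normal form}.

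\begin{lemma}\label{norm}
The function $\lambda$ is constant on $J$.
\end{lemma}

\begin{proof}
The correction term in \eqref{coordinates} is locally constant on classical points wherever it is defined. So the hypothesis of Theorem \ref{rigidity} persists in the new coordinate: there are $a\in J_I$ and $0<r<1$ such that $\lambda$ takes a single value $c$ on $J_I\cap D(a,r)$. Let $y\in(a,\zeta_0]$ be the Berkovich point of the disk $D(a,r)$. By Lemma \ref{normal form}(iii), we have $f^n(y)\notin B$ for some $n\geq1$. Let $A$ be the component of $f^{-n}(B)$ containing $a$. It does not contain $y$, so its classical points lie in $D(a,r)$.

By (B2), the affinoid algebra of $A$ is a finite torsion-free module over the principal ideal domain $\C_v\langle w\rangle$ of power series converging on $B$. It is therefore free, of some rank $s\geq1$. The zeros of $Q_n$ are sent to $\infty$ by $f^n$, so $Q_n$ is a unit on $A$. Its norm $\nu$ is then a unit of $\C_v\langle w\rangle$, and so $|\nu|$ is constant on $B$. For classical $w\in B$ we have
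$$\nu(w)=\prod_{i=1}^s Q_n(z_i),$$
where $z_1,\dots,z_s$ are the solutions in $A$ of $f^n(z)=w$, listed with multiplicity.

If $w\in J_I$, then each $z_i$ lies in $J_I\cap D(a,r)$. Summing \eqref{functional} over the $z_i$ gives
$$s\,\lambda(w)=s\,d^nc-\log|\nu(w)|.$$
The right side does not depend on $w$. Thus $\lambda$ is constant on $J_I$, and by continuity on $J$.
\end{proof}

\subsection{Proof of Theorem \ref{rigidity}}
By Lemma \ref{norm} and \eqref{functional}, the function $|Q|$ takes a single value $q>0$ on $J$. We must show that $|Q|=q$ on all of $f^{-1}(B)$. Let $E=f^{-1}(\zeta_0)$. By Lemma \ref{normal form}(ii) and \eqref{below}, each point of $E$ has a Julia point below it. Hence $|Q|\geq q$ on $E$.

Fix $y\in E$ and a direction $D_1\subset B$ from $\zeta_0$ that meets $J$. Since $f$ is open, $y$ lies on the boundary of some component $V$ of $f^{-1}(D_1)$. The closure of $V$ lies in $f^{-1}(B)$, which contains neither $\infty$ nor a zero of $Q$. So $\log|Q|$ is harmonic on $V$ and continuous on $\overline V$. Because $\partial V\subset E$, we have $|Q|\geq q$ on $V$. On the other hand $f(V)=D_1$, so $V$ contains a Julia point, and there $|Q|=q$. A harmonic function that attains its minimum on a connected open set is constant. Therefore $|Q(y)|=q$.

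Each component of $f^{-1}(B)$ is an affinoid with boundary in $E$, on which $Q$ is invertible. The maximum principle, applied to $Q$ and to $1/Q$, shows that $|Q|=q$ on the whole component. Together with Lemma \ref{normal form}(i), this is \eqref{spl}. \qed

\section{Irrationality}

In this section we prove Theorems \ref{many} and \ref{classification}.

\subsection{Proof of Theorem \ref{many}}
By Theorem \ref{repelling}, the set $J\cap\C_v$ is nonempty. It is closed in $\C_v$, and so is a complete metric space. By Theorem \ref{rigidity}, each level set of the continuous function $\lambda$ is nowhere dense in it. There are only countably many algebraic numbers, so (a) follows from Baire's theorem.

For (b), Theorem \ref{repelling} provides infinitely many repelling classical cycles. Choose a point $p$ in one of them which is not in the forward orbit of a critical point or of $\infty$, and let $g$ be an iterate of $f$ fixing $p$. On a small disk $D=D(p,r)$, the inverse branch $\phi$ of $g$ fixing $p$ is a strict contraction.

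By Theorem \ref{rigidity}, $\lambda$ is not constant on $D\cap J$. The backward orbit of $p$ under $g$ is dense in $J$, so there are $p'\in D$ and $i\geq1$ with
$$g^i(p')=p\quad\text{and}\quad\lambda(p')\neq\lambda(p).$$
By the choice of $p$, the map $g^i$ has a local inverse $\psi$ with $\psi(p)=p'$. For $\ell$ large, both
$$\phi_0=\phi^{i+\ell}\quad\text{and}\quad\phi_1=\psi\circ\phi^{\ell}$$
are strict contractions of $D$ into itself. They are inverse branches of the same iterate $f^n=g^{i+\ell}$, and are given by power series over $L=k_v(p,p')$.

For $\epsilon=0,1$, the analytic function $Q_n\circ\phi_\epsilon$ has no zero on $D$. So $\log|Q_n\circ\phi_\epsilon|$ is a constant $q_\epsilon\in\Q$, and \eqref{functional} becomes
$$\lambda(\phi_\epsilon(w))=d^{-n}(\lambda(w)+q_\epsilon),\qquad w\in D.$$
Taking $w=p$ shows that $q_0\neq q_1$. Given a sequence $(\epsilon_j)$, the point
$$a=\lim_{j\to\infty}\phi_{\epsilon_0}\circ\cdots\circ\phi_{\epsilon_j}(p)$$
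lies in $J\cap L$ and satisfies $\lambda(a)=\sum_{j\geq0}q_{\epsilon_j}d^{-n(j+1)}$. This proves (b), with $\alpha=q_0/(d^n-1)$ and $\beta=(q_1-q_0)/d^n$. \qed

\subsection{Proof of Theorem \ref{classification}}
A map outside classes (1)--(3) lies in class (4), by Theorem \ref{many}. In classes (1) and (2), all classical points are in the Fatou set, so $\lambda(\C_v)\subset\Q$ by Proposition \ref{fatou}.

Suppose that \eqref{spl} holds, with $|Q|=q$ on $f^{-1}(B)$. The disk $\bP^1\setminus B$ is forward invariant, so it lies in the Fatou set, and $J\subset f^{-1}(B)$. On $J$, the function $\lambda$ is bounded and satisfies $\lambda\circ f=d\lambda-\log q$. It follows that
$$\lambda=\frac{\log q}{d-1}\in\Q\quad\text{on } J.$$
With Proposition \ref{fatou}, this shows that all local heights are rational in class (3).

It remains to see that classes (1)--(3) are disjoint. Class (1) is disjoint from (3) by definition, and from (2) by the cardinality of $J$. In class (3), the constancy of $\lambda$ on $J$ and \eqref{strict} show that no Julia point is below another. In class (2), $J$ contains three points of a segment, and two of these must be comparable. \qed

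\begin{remark}\label{finite test}
The proof of Theorem \ref{rigidity} identifies the coordinate in which to check \eqref{spl}. The point $\infty$ is an attracting fixed point, and $\bP^1\setminus B$ is the largest forward-invariant open disk containing it. In that coordinate, it suffices to compare the values of $|Q|$ at the at most $d$ preimages of $\zeta_0$. In the language of \cite[\S4]{DG}, the order function must take the same value at all of these preimages.
\end{remark}

\begin{example}
Suppose that $v(t)=1$. Choose distinct $c_1,\dots,c_d\in K$ and positive integers $e_1,\dots,e_d$, and let
$$f(z)=\frac{P(z)}{Q(z)}=\frac{\prod_i(z-c_i)}{t\prod_i(z-c_i-t^{e_i})}.$$
The preimage of $D(0,1)$ is the union of the disks $D(c_i,|t|^{e_i+1})$, each of which is expanded bijectively onto $D(0,1)$. On the $i$-th disk, $v(Q)=e_i+1$. If all $e_i$ are equal, then $f$ is strongly polynomial-like, although all of its poles lie in the unit disk. Otherwise $f$ is in class (4), since a point with itinerary $(i_n)$ has local height $-\sum_{n\geq0}(e_{i_n}+1)d^{-n-1}$.
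\end{example}

\section{Transcendental heights in higher dimension}

In this section we prove Theorem \ref{plane}. Put
$$F(x,y,z)=\big(x(tx^m+y^m),\ y(ty^m+z^m),\ z(tz^m+x^m)\big).$$
Suppose that $t\neq0$ and $F(x,y,z)=0$. If $x=0$, then the third coordinate gives $z=0$, and the second gives $y=0$; the same holds cyclically. If $xyz\neq0$, then multiplying the equations $y^m=-tx^m$, $z^m=-ty^m$, $x^m=-tz^m$ gives $t^3=-1$. Thus, for $t\neq0$,
\begin{equation}\label{base points}
F(x,y,z)=0,\ (x,y,z)\neq0\quad\Longrightarrow\quad xyz\neq0\ \text{ and }\ t^3=-1.
\end{equation}
In particular $f$ is a morphism over $\Q(t)$. The coordinates $w_i$ vanish along the orbit of $a_r$, so we may assume that $N=2$.

\subsection{Degrees along the orbit}
Fix $r\geq4$, and let $v$ be the order of vanishing at $t=0$. Starting from $A_0=(1,t,t^r(1+t^3))$, define
$$A_{n+1}=t^{-\sigma_n}F(A_n),$$
where $\sigma_n$ is the least valuation of a coordinate of $F(A_n)$. The coordinates of $A_n$ are nonzero polynomials in $t$ with nonnegative integer coefficients. We write $\deg A_n$ for the largest of their degrees.

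\begin{lemma}\label{degree}
We have $\hhat_f(a_r)=r+3+\sum_{n\geq0}(1-\sigma_n)\,d^{-n-1}$.
\end{lemma}

\begin{proof}
The third coordinate of each $A_n$ is divisible by $1+t^3$. By \eqref{base points} and induction, the coordinates of $A_n$ have no common zero in $K^*$, and by construction they have none at $t=0$. Hence $h(f^n(a_r))=\deg A_n$.

Let $\delta=\deg A_n$. Then $F(A_n)$ has degree at most $d\delta+1$. Its coefficients of $t^{d\delta+1}$ are the $d$-th powers of the coefficients of $t^\delta$ in $A_n$, so they are not all zero. Therefore $\deg A_{n+1}=d\deg A_n+1-\sigma_n$. Since $\deg A_0=r+3$, the formula follows.
\end{proof}

\subsection{The sequence of valuations}
For an integer $\rho\geq1$, define $\Phi(\rho)=Y_\rho$ by the recursion
$$Y_0=1,\qquad Y_{i+1}=Y_i+\min\{mY_i,\ m(\rho-i)-1\}\quad(0\leq i<\rho).$$
Put $r_0=r$, $r_{j+1}=\Phi(r_j)$, and $s_j=\sum_{i=0}^j(r_i+1)$.

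\begin{lemma}\label{series}
We have $\hhat_f(a_r)=r+3+\sum_{j\geq0}d^{-s_j}$.
\end{lemma}

\begin{proof}
Since all coefficients are nonnegative, no cancellation occurs in computing $F(A_n)$. If the coordinates of $A_n$ have valuations $(X,Y,Z)$, then those of $F(A_n)$ have valuations
$$X+\min\{1+mX,mY\},\quad Y+\min\{1+mY,mZ\},\quad Z+\min\{1+mZ,mX\}.$$
We need two cases, both with $X=0$ and $Y\geq1$. The valuations of $A_{n+1}$ are
$$\begin{array}{lll}
\big(0,\ Y+\min\{mY,mZ-1\},\ Z-1\big), & \text{with }\sigma_n=1, & \text{if } Z\geq1;\\[2pt]
(1,\ Y,\ 0), & \text{with }\sigma_n=0, & \text{if } Z=0.
\end{array}$$
Starting from $(0,1,\rho)$, we therefore make $\rho$ steps with $\sigma=1$ and arrive at $(0,\Phi(\rho),0)$. One further step, with $\sigma=0$, leads to $(1,\Phi(\rho),0)$. This is a cyclic permutation of $(0,1,\Phi(\rho))$, and $F$ commutes with cyclic permutations of the coordinates. The pattern thus repeats with $\Phi(\rho)$ in place of $\rho$.

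As $A_0$ has valuations $(0,1,r)$, we conclude that $\sigma_n=0$ when $n+1$ is one of the $s_j$, and $\sigma_n=1$ otherwise. Now apply Lemma \ref{degree}.
\end{proof}

\begin{lemma}\label{growth}
For all $\rho\geq1$, we have $\rho^2/4<\Phi(\rho)\leq m\rho^2$.
\end{lemma}

\begin{proof}
Each increment $Y_{i+1}-Y_i$ is at most $m\rho-1$, which gives the upper bound. It is also at least $\min\{Y_i,\rho-i-1\}$. By induction $Y_i\geq i+1$ for $i<\rho$, and so
$$\Phi(\rho)\geq1+\sum_{i=0}^{\rho-1}\min\{i+1,\rho-i-1\}=1+\lfloor\rho^2/4\rfloor.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{plane}}
Since $r\geq4$, Lemma \ref{growth} shows that $(r_j)$ is strictly increasing, and that $r_{j+1}\geq2r_j$ once $r_j\geq8$. Hence $s_j=O(r_j)$, while $s_{j+1}>r_j^2/4$. Therefore $s_{j+1}/s_j\to\infty$, and the series in Lemma \ref{series} is a Liouville number.

For the last assertion, note that Lemma \ref{growth} gives $r_{j+1}/4\geq(r_j/4)^2$ and $mr_{j+1}\leq(mr_j)^2$. If $r\geq8$, then also $r_j\leq s_j\leq4r_j$, and so
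$$(r/4)^{2^j}\leq s_j\leq(4mr)^{2^j}.$$
Fix $\ell\geq1$, put $R=128m$, and consider the values $r=R^{\ell+i}$ for $0\leq i<\ell$. Let $u_{j\ell+i}$ be the exponent $s_j$ belonging to $r=R^{\ell+i}$. The bounds above give
$$u_{n+1}/u_n\geq\big(R/(64m)\big)^{2^j}=2^{2^j}\qquad\text{for } n=j\ell+i.$$
Up to integers, the $\ell$ corresponding heights are
$$\xi_i=\sum_{n\equiv i \bmod \ell}d^{-u_n},\qquad 0\leq i<\ell.$$
The usual argument for gap series shows that they are algebraically independent. Indeed, suppose that $H$ is a nonzero integer polynomial of least total degree $e$ vanishing at $\xi=(\xi_0,\dots,\xi_{\ell-1})$. Then $\partial_iH(\xi)\neq0$ for some $i$. For $n\equiv i\bmod\ell$, let $\xi^{(n)}$ be obtained from $\xi$ by keeping only the terms of index less than $n$. As $n\to\infty$,
$$H(\xi^{(n)})=-d^{-u_n}\big(\partial_iH(\xi)+o(1)\big).$$
For large $n$ this is nonzero and smaller in absolute value than $d^{-eu_{n-1}}$. But it is an integer multiple of $d^{-eu_{n-1}}$, a contradiction. As $\ell$ was arbitrary, the theorem follows. \qed

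\begin{remark}
The proof of Lemma \ref{series} uses only the valuations of the coordinates of $A_0$ and the positivity of their leading coefficients at $t=0$. The local height at $t=0$ is therefore constant, and transcendental, on a whole neighborhood of $a_r$ in $\P^2(\C_v)$. Thus Proposition \ref{fatou} has no analogue in dimension $2$.
\end{remark}

\section{Positive characteristic}

In this section we prove Theorem \ref{char p}, taking $K=\overline{\F}_p$. The map is a perturbation of $(z^p-z)/t$, which acts on $\F_p[[t]]$ as a full shift; compare \cite{WS}. As in the examples of \cite{DG, DM}, the local height will record the itinerary. Let
$$R(z)=\prod_{i=1}^{p-1}\big((z-i)^2+t\big)^i,\qquad f(z)=\frac{z^p-z}{t}+\frac{t^{2p}}{R(z)}.$$
Then $f=P/Q$ with $P=(z^p-z)R+t^{2p+1}$ and $Q=tR$, and $f$ has degree $d=p^2$. It has good reduction at each $t_0\in K^*$, so these places contribute nothing to the height of $a=t^2$.

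At $t=\infty$, the inequality $|z|\geq|t|^2$ implies that $|P(z)|=|z|^d$ and $|f(z)|=|z|^p/|t|>|z|$. Hence $a$ has infinite orbit, and its local height at this place is $\log|a|=2$.

At $t=0$, let $z\in\F_p[[t]]$ have residue $i\in\{0,\dots,p-1\}$. Then $v(R(z))=i$, and so $f(z)\in\F_p[[t]]$. If $z'\in\F_p[[t]]$ is another point with the same residue, then
$$v\Big(\frac{t^{2p}}{R(z)}-\frac{t^{2p}}{R(z')}\Big)\geq2p-2i+v(z-z')>v(z-z'),$$
and therefore $v(f(z)-f(z'))=v(z-z')-1$. It follows that a point of $\F_p[[t]]$ is determined by the sequence of residues along its orbit. Since $a$ has infinite orbit, its sequence of residues $(i_n)$ is not eventually periodic.

By \eqref{functional} and the boundedness of the local height on $\F_p[[t]]$, we obtain
$$\hhat_f(a)=2-\sum_{n\geq0}\frac{1+i_n}{d^{\,n+1}}.$$
The series is a base-$d$ expansion that is not eventually periodic, so its sum is irrational. \qed

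\end{document}
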